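\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\age}{\operatorname{age}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1:}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Decoding Cohen-Haeupler-Schulman Tree Codes\\ to Nearly Half the Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cohen, Haeupler and Schulman built explicit binary tree codes over a polylogarithmic alphabet from an integer tree code of distance $1/2$. The best polynomial time decoder known for these codes, due to Narayanan and Weidner, is randomized. At length $n$ it corrects about $\sqrt n$ errors in the integer code and about $n^{3/4}$ errors in the binary code. We give deterministic polynomial time decoders that correct a constant fraction of errors. For the integer code the fraction is $1/4-\epsilon$ for any fixed $\epsilon>0$, and the constant $1/4$ is optimal. For the binary code of distance $1/3$ the fraction is $1/6$, and for its variants of larger distance it approaches $1/2$. The main ingredient is a structure theorem: on most short intervals, the integer code lies exponentially close to a real Reed-Solomon code, and these local codes account for nearly all of its redundancy.
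\end{abstract}

\section{Introduction}

\subsection{Tree Codes}
A tree code encodes a message one symbol at a time, without looking ahead. It has distance $\delta$ if, over every stretch of time that starts at the first disagreement of two messages, their encodings differ in at least a $\delta$ fraction of the positions. Schulman \cite{sch93,sch96} introduced tree codes to protect interactive protocols from noise. With distance $\delta$, a message symbol is determined by its predecessors and the received word, provided that less than a $\delta/2$ fraction of the symbols sent from then on are corrupted. This paper is about computing that symbol efficiently.

\subsection{Cohen-Haeupler-Schulman Tree Codes and their Decoding}
The construction of Cohen, Haeupler and Schulman (CHS) \cite{chs} starts from the integer tree code
\[
TC_\Z:(z_0,\dots,z_{n-1})\longmapsto\big((z_0,a_0),\dots,(z_{n-1},a_{n-1})\big),\qquad z_i=\sum_{j\le i}a_j\binom ij ,
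\]
which pairs the values of a polynomial with its coefficients in the Newton basis. It has distance $1/2$. Concatenation with block codes turns it into a binary tree code of distance $1/3$ over an alphabet of size $(\log n)^{O(1)}$. A padded variant reaches any constant distance below $1$.

Narayanan and Weidner \cite{nw} gave the first nontrivial polynomial time decoder. Their randomized algorithm recovers $z_0$ in the presence of $\Omega(\sqrt{n/\log n})$ corrupted pairs, which yields $\Omega(n^{3/4}/\sqrt{\log n})$ errors for the binary code. They left open the correction of a constant fraction of errors, and proposed convex optimization as a possible route to $n/(\log n)^{O(1)}$ errors.

\subsection{Decoding by Successive Approximation}
We work over the real numbers and keep track of the sizes of the errors. The decoder stores an upper bound on the error in each coordinate. In each round it halves one of these bounds, and after polynomially many rounds it recovers the message by rounding. There are four ingredients.

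\head{Online Positivity} Take a codeword with as many prescribed zeros as the dimension allows, and divide its polynomial by the linear factors of the prescribed zero values. We show that the Newton coefficients of the quotient, with respect to the remaining nodes, all have the same sign. The codeword is therefore a sum of products of linear factors, with no cancellation among the terms.

\head{Local Reed-Solomon Structure} Since nothing cancels, a bound on the codeword is a bound on each term. On a typical interval of length $\delta n$, for a small constant $\delta$, the terms that matter share most of their factors. Up to an exponentially small error, all codewords obeying the current bounds then lie in one Reed-Solomon code on that interval. The redundancies of these local codes add up to almost $n$, which is the redundancy of the whole code.

\head{Estimating One Error} In some interval the errors number less than half the local redundancy. There a linear program plays the role of the error locator equation and estimates one error accurately. To choose the interval and the coordinate, it needs a coarse histogram of the error positions. There are only polynomially many histograms to try.

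\head{From Histograms to Error Correction} A wrong histogram may lead to a wrong answer. Re-encoding does not expose this, because the later message symbols need not be determined at all. We instead run the algorithm on two histograms at once, in such a way that the outcome is correct if either of them is. A dynamic program extracts the message symbol from these pairwise runs.

\medskip
The result is a decoder for errors and erasures, in which the two entries of a pair are counted separately.

\begin{theorem}\label{thm:integer}
For every fixed $\epsilon>0$ there is a deterministic algorithm with the following guarantee. Let $Z\ge2$, $z\in[-Z,Z]^n$ and $0\le s<n$. The algorithm is given $Z$, the values $z_0,\dots,z_{s-1}$ and a received word $(\hat z_i,\hat a_i)_{s\le i<n}$. Of its $2(n-s)$ entries, $f$ are erased, and the others are integers in $[-2^nZ,2^nZ]$, of which $t$ differ from the corresponding entries of $TC_\Z(z)$. If
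\[
2t+f\le(1-\epsilon)(n-s),
\]
the output is $z_s$. The running time is $n^{O_\epsilon(1)}(\log Z)^{O(1)}$.
\end{theorem}

In particular, $z_0$ is recovered in the presence of $(1/4-\epsilon)n$ corrupted pairs. The constant $1/4$ cannot be raised, even with unlimited time. To see this, take $h=\lfloor (n-1)/2\rfloor$ and $z_i=\binom{n-1-i}{h}$. Then $z_0\ne0$ and the last $h$ pairs of the encoding vanish, so some word is within distance $n/4+1$ of both this encoding and the zero word.

\begin{theorem}\label{thm:binary}
The CHS binary tree code of distance $1/3$ has a deterministic polynomial time decoder of radius $1/6$ (see Definition~\ref{def:decoder}). For every constant $\rho<1/2$, the CHS construction with suitable parameters gives binary tree codes of length $n$ and alphabet size $(\log n)^{O(1)}$ with a deterministic polynomial time decoder of radius $\rho$.
\end{theorem}

The exponent of $n$ in the running time grows rapidly as $\epsilon$ shrinks, so the algorithm is not a practical one. We do not know how to take $\epsilon=0$ in Theorem~\ref{thm:integer}.

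\subsection{Related Work}
The closest work is \cite{nw}, whose bounds are, to our knowledge, still the best for the CHS codes. We use its symmetry between the evaluation and Newton bases and follow its outline for unwrapping the binary code. Our linear programs differ from the $\ell_1$ minimization proposed there, and need no restricted isometry property. The integer code is an instance of Pudl\'ak's construction from totally nonsingular triangular matrices \cite{pud}, as Bhandari and Harsha \cite{bh} explain.

Other tree codes have been designed together with their decoders. The codes of Evans, Klugerman and Schulman \cite{eks} have polynomial size alphabets, and Braverman's \cite{bra} take subexponential time. Ben Yaacov, Cohen and Yankovitz \cite{bcy} reduced the CHS alphabet size. Recently Dittmer and Ostrovsky \cite{do} and Wang \cite{wang} independently constructed explicit tree codes with constant alphabet size and constant distance. Wang also gives a near-linear time decoder, which succeeds when every suffix has at most a $1/6144$ fraction of errors. For his large alphabet code the fraction is $1/12$. These results concern different codes and do not decode the CHS codes. Wang's alphabet size and running time are better than those in Theorem~\ref{thm:binary}, while our gain is in the radius. We know of no earlier explicit binary tree code over an alphabet of size $n^{o(1)}$ with a polynomial time decoder of radius close to $1/2$.

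Several of our tools are borrowed. Lemma~\ref{lem:descartes} adapts the classical proof of Descartes' rule of signs. Lemma~\ref{lem:positive} was suggested by the positivity of binomial determinants \cite{gv} and the Okounkov-Olshanski formula for shifted Schur functions \cite{oo}. The basis in \S\ref{sec:atoms} is a barycentric spanner \cite{ak}. The linear program in \S\ref{sec:one} is a noisy form of decoding by error locators \cite{pel}, and resembles the adaptive filters of \cite{hjno}. The dynamic program in \S\ref{sec:select} is in the style of Arora \cite{aro}, and \S\ref{sec:alphabet} uses Forney's generalized minimum distance decoding \cite{for}.

\subsection{Organization}
In \S\ref{sec:prelim} we fix notation and prove online positivity. In \S\ref{sec:alphabet} we deduce Theorem~\ref{thm:binary} from Theorem~\ref{thm:integer}. The structure theorem is proved in \S\ref{sec:structure}, and Theorem~\ref{thm:integer} in \S\ref{sec:algorithm}.

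\section{Tree Codes and Online Positivity}\label{sec:prelim}

\subsection{Tree Code Preliminaries}
Intervals such as $[i,j)$ and $[i,j]$ consist of integers. We write $x_+=\max(x,0)$, and $\omega_Q(x)=\prod_{q\in Q}(x-q)$ for a finite set $Q$. We use the fact that rational linear programs can be solved in time polynomial in their bit length \cite{kha}.

\begin{definition}[Decoder]\label{def:decoder}
A decoder of radius $\rho$ for a tree code $TC:\Sigma_1^n\to\Sigma_2^n$ receives the first $s$ symbols of a message $x$ and a word in $\Sigma_2^q$, where $0\le s<q\le n$. It must output $x_{s+1}$ whenever this word differs from $TC(x)$ in at most $\rho(q-s)$ of the positions $s+1,\dots,q$.
\end{definition}

This is the notion of \cite{nw}, except that we assume the error bound on a single suffix. If every suffix of the received word has at most a $\rho$ fraction of errors, then running the decoder for $s=0,1,\dots,q-1$ recovers all of $x_1,\dots,x_q$. That is the notion of \cite{wang}.

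It is convenient to put $b_j=(-1)^ja_j$ and to allow real entries. Define
\[
\cC_n=\Big\{(z,b)\in\R^n\times\R^n:\ z_i=\sum_{j\le i}(-1)^j\binom ijb_j\ \text{ for all }i\in[0,n)\Big\}.
\]
Each of the $2n$ \emph{coordinates} has a \emph{side} (evaluation or Newton) and a \emph{time} in $[0,n)$. A set $S$ of $n$ coordinates is an \emph{information set} if restriction to $S$ is a bijection from $\cC_n$ to $\R^S$. For $p\in S$, let $c^p$ be the codeword that is $1$ at $p$ and $0$ on the rest of $S$.

\head{Duality} Binomial inversion gives $b_j=\sum_{i\le j}(-1)^i\binom jiz_i$. Exchanging the two sides therefore preserves $\cC_n$.

\head{Shifting} Suppose a codeword of $\cC_n$ vanishes before time $s$. Delete those times, divide the entries at time $i\ge s$ by $\binom is$, and multiply the Newton side by $(-1)^s$. The result lies in $\cC_{n-s}$, because $\binom ij\binom js=\binom is\binom{i-s}{j-s}$.

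\subsection{Descartes' Rule and Newton Basis Positivity}
The Newton coefficients of a polynomial $P$ of degree less than $m$, with respect to nodes $x_0<\dots<x_{m-1}$, are the $\alpha_k$ in the expansion $P=\sum_k\alpha_k\prod_{l<k}(x-x_l)$. Let $\var(\alpha)$ be the number of sign changes of the sequence $\alpha$, ignoring zeros.

\begin{lemma}\label{lem:descartes}
Suppose $P(x_r)=0$. Let $\beta$ be the sequence of Newton coefficients of $P/(x-x_r)$ with respect to the nodes other than $x_r$. Then $\var(\beta)\le\var(\alpha)$. The inequality is strict if $P(x_l)\ne0$ for some $l<r$.
\end{lemma}
\begin{proof}
Put $\beta_{-1}=0$. Multiplying the expansion of the quotient by $x-x_r$ gives
\[
\alpha_k=\beta_{k-1}-(x_r-x_k)\beta_k\quad(k<r),\qquad\qquad\alpha_k=\beta_{k-1}\quad(k\ge r).
\]
If $\beta_0=\dots=\beta_{r-1}=0$, then $\alpha=(0,\beta)$ and $P$ vanishes at $x_0,\dots,x_r$, so the lemma holds.

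Otherwise, group the nonzero terms of $\beta_0,\dots,\beta_{r-1}$ into maximal runs of equal sign. Let the runs begin at $k_1<\dots<k_v$, and let the last one end at $k'$. For each $i$, the term $\beta_{k_i-1}$ is zero or has sign opposite to $\beta_{k_i}$. Hence $\alpha_{k_i}$ is nonzero with sign opposite to $\beta_{k_i}$. Also $\alpha_k=\beta_{k-1}$ for all $k>k'$, and $\beta_{k'}$ has the sign of $\beta_{k_v}$. It follows that
\[
\var(\alpha)\ge v+\var(\beta_{k'},\beta_{k'+1},\dots)=\var(\beta)+1.\qedhere
\]
\end{proof}

Apply the lemma repeatedly to the polynomial $\sum_j(-1)^jb_j\binom xj$ of a codeword whose first nonzero time is $s$. Each zero of $z$ after time $s$ removes a sign change, so these zeros are fewer than the nonzero $b_j$. Thus the codeword has at least $n-s+1$ nonzero coordinates. This is the uncertainty principle of \cite{chs}, over the reals. We need more information about the extremal case.

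\begin{lemma}[Online positivity]\label{lem:positive}
Let $S$ be an information set, let $p\in S$ and write $c^p=(z,b)$. Let $I'$ be the set of times of the evaluation coordinates in $S\setminus\{p\}$, and let $x_0<x_1<\cdots$ be the other times. Then
\[
z_x=\omega_{I'}(x)\sum_{k<n-|I'|}\alpha_k\prod_{l<k}(x-x_l)_+\qquad\text{for all }x\in[0,n),
\]
where the $\alpha_k$ are all nonnegative or all nonpositive.
\end{lemma}
\begin{proof}
Let $s$ be the first nonzero time of $c^p$. Both entries at time $s$ are nonzero, so $S\setminus\{p\}$ has no coordinate at that time. The coordinates before time $s$ depend only on $b_0,\dots,b_{s-1}$, so at most $s$ of them belong to $S$. Say $S\setminus\{p\}$ has $q_1$ evaluation coordinates and $q_2$ Newton coordinates after time $s$. Then $q_1+q_2\ge n-1-s$.

The polynomial of $c^p$ has at most $n-s-q_2\le q_1+1$ nonzero Newton coefficients, and so at most $q_1$ sign changes. Divide it by $x-i$ for each $i\in I'$ in turn, deleting the node $i$. The node $s$ is never deleted, and no quotient vanishes there. By Lemma~\ref{lem:descartes}, no division adds a sign change, and each of the $q_1$ divisions with $i>s$ removes at least one. The final quotient has none. Inserting positive parts changes nothing at the nodes $x_l$, and both sides of the identity vanish on $I'$.
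\end{proof}

\section{Decoding through the Alphabet Reduction}\label{sec:alphabet}
We recall the binary codes of \cite{chs}. Accounts of the construction also appear in \cite[\S3]{nw} and \cite[\S\S2--3]{bh}.

\head{Step 0} The outer code is either $TC_\Z$, with $\delta_{out}=1/2$, or a padded code, with $\delta_{out}=1-1/r$ for a constant $r$. The padded code follows each message symbol by $r-1$ zeros and outputs only the Newton coefficients, $r$ at a time. By the uncertainty principle, either code has distance $\delta_{out}$, even on real messages.

\head{Step 1} For a block length $\ell$, cut $\ell^2$ message bits into blocks of $\ell$ bits, read the blocks as integers, and apply the outer code. Each outer symbol has $O(\ell)$ bits. An inner block code of relative distance $\delta_{in}$ encodes it as $\ell$ symbols of constant size. These are sent one per step, starting once the corresponding message block is complete.

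\head{Step 2} A new copy of this code is started every $\ell^2/2$ steps.

\head{Step 3} For constants $A$ and $A_0$, this is done in parallel for $O(\log\log n)$ block lengths $\ell$, chosen so that the ranges $[A\ell,\ell^2/2]$ cover $[A_0,n]$.

\head{Step 4} Each output symbol also contains the latest $A_0$ message bits.

\medskip
The code of distance $1/3$ has $\delta_{out}=1/2$, $\delta_{in}=5/6$ and $A=16$. As in \cite[\S3]{nw}, we use a polynomial time decoder for the inner code that corrects fewer than $\delta_{in}\ell/2$ errors. For every constant $\delta_{in}<1$, concatenated Reed-Solomon codes give inner codes with such a decoder \cite{for}.

\begin{theorem}\label{thm:wrap}
For every constant $\rho<\frac12\delta_{in}\delta_{out}(1-2/A)$, the binary code above has a deterministic polynomial time decoder of radius $\rho$.
\end{theorem}

For the code of distance $1/3$ the bound is $35/192>1/6$. The bound tends to $1/2$ as $r$ and $A$ grow and $\delta_{in}$ tends to $1$. So Theorem~\ref{thm:binary} follows.

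\begin{proof}
Fix $\epsilon>0$ with $2\rho\le\delta_{in}(1-2/A)(\delta_{out}-3\epsilon)$. Suppose $L$ outer symbols follow a known prefix, with $t$ of them wrong and $f$ erased. Theorem~\ref{thm:integer} recovers the next outer message symbol when
\begin{equation}\label{eq:outer}
2t+f\le(\delta_{out}-\epsilon)L.
\end{equation}
For $TC_\Z$ this is because $2(2t+f)\le(1-\epsilon)L$. For the padded code, regard the $L$ message values as erased and the padding zeros as received correctly, and note that $r(2t+f)+L\le(1-\epsilon)rL$.

Now take $s$ and $q$ as in Definition~\ref{def:decoder}, and let $\Delta=q-s$. If $\Delta\le A_0$, a majority vote over the copies of $x_{s+1}$ from Step 4 succeeds. Otherwise choose $\ell$ with $A\ell\le\Delta\le\ell^2/2$, and a copy of its code that covers the positions $s+1,\dots,q$. The blocks of this copy before the one containing $x_{s+1}$ are known. Starting with that block, some number $L\ge\Delta/\ell-2\ge(1-2/A)\Delta/\ell$ of inner codewords have been sent in full within these positions. If the $j$th has $e_j$ errors, then
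\[
\sum_j\frac{2e_j}{\delta_{in}\ell}\le(\delta_{out}-3\epsilon)L.
\]
Decode each inner word to a tentative outer symbol. If an inner codeword is found at distance $d_j<\delta_{in}\ell/2$, put $\pi_j=2d_j/(\delta_{in}\ell)$. Otherwise pick any tentative symbol and put $\pi_j=1$. Define the cost of a set $T$ of indices as $\sum_{j\in T}\pi_j+\sum_{j\notin T}(2-\pi_j)$. Let $T^*$ be the set of indices whose tentative symbol is right. A wrong inner codeword forces $e_j\ge\delta_{in}\ell-d_j$, and a failure forces $e_j\ge\delta_{in}\ell/2$. So index $j$ contributes at most $2e_j/(\delta_{in}\ell)$ to the cost of $T^*$, which is therefore at most $(\delta_{out}-3\epsilon)L$.

Suppose $L\ge4/\epsilon^2$. Take a prime $P\in[L,2L]$ and uniformly random residues $u,v$ modulo $P$. Erase symbol $j$ when $(uj+v)\bmod P$ is less than $\pi_jP$. These events are pairwise independent, and their probabilities are within $1/P$ of the $\pi_j$. Thus $2t+f$ has mean at most $(\delta_{out}-3\epsilon)L+1$ and variance at most $L$. By Chebyshev's inequality, \eqref{eq:outer} holds for at least three quarters of the pairs $(u,v)$. Run the outer decoder for all pairs and take the majority answer.

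Suppose $L<4/\epsilon^2$. For each $T$ of cost less than $\delta_{out}L$, use linear algebra to look for a real outer codeword that extends the known prefix and matches the tentative symbols on $T$. This succeeds at least for $T^*$. Every index outside $T\cap T^*$ contributes at least $2$ to the sum of the costs of $T$ and $T^*$. So any codeword found differs from the true one in fewer than $\delta_{out}L$ symbols, and it has the correct next message symbol.
\end{proof}

\section{Local Reed-Solomon Structure}\label{sec:structure}
From now on $\epsilon\le2^{-7}$ is a fixed power of two. We will often use the following estimate. If $Q,Q'\subseteq[0,L)$ have the same size $q$, and $x,x'\in[0,L)$ with $x'\notin Q'$, then
\begin{equation}\label{eq:product}
|\omega_Q(x)|\le2^{3L}|\omega_{Q'}(x')|.
\end{equation}
Indeed, $|\omega_Q(x)|\le L^q$. Separating the points to the left and right of $x'$ gives $|\omega_{Q'}(x')|\ge q!/2^q$. Finally, $(2L)^q/q!\le e^{2L}\le2^{3L}$.

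Give each coordinate $p$ of $\cC_L$ a positive rational weight $V_p$, and let
\[
\cB=\{u\in\cC_L:\ |u_p|\le V_p\text{ for all }p\}.
\]
Call $p$ \emph{heavy} if $V_p\ge2^{-6L}$. A \emph{window} is an interval of times on one side. Once a side is fixed, we identify coordinates with their times.

\begin{theorem}\label{thm:structure}
For every $K\ge1$ there are rationals $\delta,\gamma\in(0,1)$ and an integer $L_0$, depending only on $\epsilon$ and $K$, with the following property. Suppose that $V_p\le2^{KL}$ for all $p$, and that some codeword in $\cB$ has an entry of absolute value at least $1$ at a given time $s\le\epsilon L$.
\begin{enumerate}[(i)]
\item At least $(1-2\epsilon)L$ coordinates are heavy.
\item If $L\ge L_0$, one can compute in polynomial time disjoint windows $w$ of length $d=\lfloor\delta L\rfloor$, integers $r_w\ge1$ and sets $Q_w\subseteq[0,L)\setminus w$ such that:
\begin{enumerate}[(a)]
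\item $\sum_wr_w\ge(1-24\epsilon)L$, and each $w$ contains at least $r_w$ heavy coordinates;
\item for every $u\in\cB$ and every $w$, there is a polynomial $P$ of degree less than $d-r_w$ with
\[
|u_x-\omega_{Q_w}(x)P(x)|\le\eta V_x\quad\text{for all }x\in w,\qquad\text{where }\eta=2^{-\lfloor\gamma L\rfloor}.
\]
\end{enumerate}
\end{enumerate}
\end{theorem}

The proof takes up the rest of this section.

\subsection{Decomposition into Atoms}\label{sec:atoms}
We first find an information set $S$ such that $V_p|c^p_q|\le2V_q$ for all $p\in S$ and all coordinates $q$. Start with the evaluation side, and exchange $p$ for $q$ whenever the inequality fails. Let $\Delta_S$ be the minor indexed by $S$ of the integer generator matrix of $\cC_L$. An exchange multiplies $|\Delta_S|$ by $|c^p_q|$, so it more than doubles $|\Delta_S|/\prod_{p\in S}V_p$. Since $1\le|\Delta_S|\le2^{O(L^2)}$, the process ends in polynomial time. Now each $V_pc^p/2$ lies in $\cB$, and every $u\in\cB$ is a combination of these $L$ codewords with coefficients of absolute value at most $2$.

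Fix a side. By duality, Lemma~\ref{lem:positive} applies to it. Let $I$ be the set of times of $S$ on this side, and put
\[
J=[0,L)\setminus I=\{j_0<\dots<j_{M-1}\},\qquad N_k(x)=\prod_{l<k}(x-j_l)_+\quad(0\le k\le M).
\]
The sets $J$ of the two sides have total size $L$. An \emph{atom of index $k$} is a function on $[0,L)$ of the form
\[
f(x)=\alpha\,\omega_{I'}(x)N_k(x),\qquad I'=I\ \text{ or }\ I'=I\setminus\{\iota\}\text{ for some }\iota\in I,
\]
such that $|f(x)|\le V_x$ for all $x$.

Consider the expansion of $V_pc^p/2$ given by Lemma~\ref{lem:positive}. At each $x$ its terms have a common sign, so each term is bounded by $V_x$ in absolute value. Each term also has the form above. (If $p$ is the time $\iota$ on our side, the nodes are $J\cup\{\iota\}$. In a term with the factor $(x-\iota)_+$, the other positive parts vanish at all nodes before $\iota$, so this factor may be replaced by $x-\iota$ and absorbed into $\omega_I$.) Hence
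\begin{equation}\label{eq:atoms}
\text{on this side, every $u\in\cB$ equals }\textstyle\sum_f\theta_ff\text{, with at most $L^2$ atoms $f$ and }|\theta_f|\le2.
\end{equation}

Take the codeword in the hypothesis of the theorem. Whichever side its large entry is on, the binomial relations give it an entry of absolute value at least $2^{-L}$ on our side, at some time $x^*\le s$. By \eqref{eq:atoms}, some atom $f^*$ has $|f^*(x^*)|\ge2^{-L}/(2L^2)\ge2^{-3L}$. Every $N_k$ is nondecreasing, so \eqref{eq:product} gives
\begin{equation}\label{eq:heavy}
V_x\ge|f^*(x)|\ge2^{-6L}\qquad\text{for all }x\in J\text{ with }x\ge s.
\end{equation}
Over the two sides this produces at least $L-2s$ heavy coordinates, proving (i).

\subsection{The Envelope and Good Windows}
We keep the side fixed. If $J$ is empty we take no windows on it. Otherwise define, for $k<M$ and real $x$,
\[
\lambda_k=\min_{l\ge k}\frac{V_{j_l}}{|\omega_I(j_l)|N_k(j_l)},\qquad G(x)=\max_{k<M}\lambda_kN_k(x).
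\]
Let $k(x)$ be the largest index attaining this maximum. The function $G$ is positive and nondecreasing. For $k<k'$, the function $N_{k'}$ is $N_k$ times a nondecreasing function, so $k(x)$ is nondecreasing too.

On $J$ we have $|\omega_I|/L\le|\omega_{I'}|\le|\omega_I|$. So every atom $f$ of index $k<M$ satisfies
\begin{equation}\label{eq:coef}
|\alpha|\le L\lambda_k,\qquad|f(x)|\le L|\omega_I(x)|\lambda_kN_k(x)\le L|\omega_I(x)|G(x)\le LV_x\quad(x\in J).
\end{equation}
Atoms of index $M$ vanish on $J$. Combining \eqref{eq:product}, \eqref{eq:heavy} and \eqref{eq:coef} with the upper bound on the weights, we get
\begin{equation}\label{eq:growth}
G(x')\le2^{(K+10)L}G(x)\qquad\text{for all }x,x'\in J\cap[s,L).
\end{equation}

Choose a rational $0<\delta\le\epsilon/2$ so small that
\[
\frac{\epsilon^2}2\ln\frac{\epsilon^3}{80\delta}>K+10 .
\]
Assume $L$ is large, and put $d=\lfloor\delta L\rfloor$ and $D=40d/\epsilon^2$. Call $j_i$ \emph{crowded} if $j_i\ge s$, $i\le M-2$ and $k(j_i)\ge i-D$. At a crowded point the dominant product may have roots nearby, which would spoil a polynomial approximation. The bound \eqref{eq:growth} makes such points rare.

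\begin{lemma}\label{lem:crowded}
Fewer than $2\epsilon L$ points are crowded.
\end{lemma}
\begin{proof}
Suppose not. Let $H=\lfloor\epsilon L\rfloor$, and let $T$ be the set of $i\ge H$ for which $j_i$ is crowded. Then $|T|\ge\epsilon L$. For $i\in T$, evaluating the term that is dominant at $j_i$ at the point $j_i+1$ gives
\[
\ln\frac{G(j_{i+1})}{G(j_i)}\ \ge\sum_{l<k(j_i)}\ln\Big(1+\frac1{j_i-j_l}\Big)\ \ge\ \frac12\sum_{D<t\le H}\frac1{j_i-j_{i-t}}.
\]
For fixed $t$ we have $\sum_{i\in T}(j_i-j_{i-t})\le tL$, since each gap of $J$ is counted at most $t$ times. By Cauchy-Schwarz, $\sum_{i\in T}1/(j_i-j_{i-t})\ge\epsilon^2L/t$. Summing over $t$,
\[
\ln\frac{G(j_{M-1})}{G(j_{\min T})}\ \ge\ \frac{\epsilon^2L}2\ln\frac{H+1}{D+1}\ \ge\ \frac{\epsilon^2L}2\ln\frac{\epsilon^3}{80\delta}\ >\ (K+10)L .
\]
This contradicts \eqref{eq:growth}.
\end{proof}

Cut the time axis into intervals $w=[x_0,x_0+d)$, with $x_0$ a multiple of $d$. For each one put $k_-=k(x_0-d)$ and $k_+=k(x_0+2d)$. Call $w$ a \emph{good window} if
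\begin{enumerate}[(1)]
\item $s\le x_0$ and $x_0+d\le j_{M-1}$;
\item $k_+-k_-\le d/\epsilon$;
\item $w$ contains a point of $J$ that is not crowded.
\end{enumerate}
The intervals failing the first condition contain at most $\epsilon L+2d$ points of $J$. The differences $k_+-k_-$ sum to at most $3L$, so the intervals failing the second contain at most $3\epsilon L$ points. Those failing the third contain at most $2\epsilon L$ points of $J$, by Lemma~\ref{lem:crowded}. In total, the good windows miss at most $7\epsilon L$ points of $J$.

Let $h=\lceil\epsilon d\rceil$. For a good window $w$, put
\begin{gather*}
w^+=[x_0-h,x_0+d+h),\qquad k_0=\max(0,k_--d),\qquad k_1=k_++d,\\
r_w=|J\cap w|-4h,\qquad Q_w=(I\setminus w^+)\cup\{j_l:l<k_0\}.
\end{gather*}
We output the good windows with $r_w\ge1$, on both sides. All of this can be computed in polynomial time. For large $L$,
\[
\sum_wr_w\ge L-14\epsilon L-\frac{2L}d\cdot4h\ge(1-24\epsilon)L.
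\]
The points of $J\cap w$ are heavy by \eqref{eq:heavy}. This proves (a).

\subsection{Approximation on a Good Window}
Fix a good window $w$, and a point $j_i\in w$ that is not crowded. Then
\[
k_1\le k(j_i)+d/\epsilon+d<i-D+d/\epsilon+d.
\]
Since $j_i-j_l\ge i-l$ for $l\le i$, and $j_i<x_0+d$, it follows that
\begin{equation}\label{eq:far}
x_0-j_l\ge30d/\epsilon^2\qquad\text{for all }l<k_1.
\end{equation}
In particular $Q_w$ is disjoint from $w$. Let $\mathcal G$ be the space of functions $\omega_{Q_w}P$ on $w$ with $\deg P<d-r_w=|I\cap w|+4h$. We show that every atom agrees with an element of $\mathcal G$ to within $2^{-\Omega(L)}V_x$ at each $x\in w$. The implied constants depend only on $\epsilon$ and $K$. By \eqref{eq:atoms}, this gives (b) for suitable $\gamma$ and $L_0$.

\head{Atoms of index $k\in[k_0,k_1]$} By \eqref{eq:far}, on $w$ the ratio $N_k/N_{k_0}$ is a positive constant times
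\[
\prod_{l=k_0}^{k-1}(1+\xi_l),\qquad0\le\xi_l=\frac{x-x_0}{x_0-j_l}\le\frac{\epsilon^2}{30}.
\]
There are at most $3d/\epsilon$ factors, so $\sum_l\xi_l\le\epsilon d/10$. Expand the product in powers of $x-x_0$ and drop the terms of degree at least $h$. The product is at least $1$, and the dropped terms sum to at most
\[
2^{-h}\prod_l(1+2\xi_l)\le2^{-\epsilon d}e^{\epsilon d/5}=2^{-\Omega(L)}.
\]
If $I'=I\setminus\{\iota\}$ with $\iota\notin w^+$, we make one more change. Write $\omega_{I'}=\omega_I/(x-\iota)$, let $\bar x$ be the midpoint of $w$, and replace $1/(x-\iota)$ by
\[
\frac1{x-\iota}\left(1-\Big(\frac{x-\bar x}{\iota-\bar x}\Big)^h\right).
\]
This is a polynomial of degree $h-1$, and its relative error on $w$ is at most $(1+2\epsilon)^{-h}=2^{-\Omega(L)}$.

In either case the result is $\omega_{Q_w}$ times a polynomial of degree at most $|I\cap w^+|+2(h-1)$, so it lies in $\mathcal G$. It differs from $f(x)$ by at most $2^{-\Omega(L)}|f(x)|\le2^{-\Omega(L)}V_x$.

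\head{Other atoms} Atoms of index $M$ vanish on $w$, because $w$ lies before $j_{M-1}$. Let $k<M$ lie outside $[k_0,k_1]$, and put $\eta_0=(1-d/(2L))^d=2^{-\Omega(L)}$. We claim that
\begin{equation}\label{eq:small}
\lambda_kN_k(x)\le\eta_0G(x)\qquad\text{for all }x\in w.
\end{equation}
For $x'+d\le x''\le2L$ we have $(x'-j_l)_+\le(1-d/(2L))(x''-j_l)_+$. So if $F$ is a positive multiple of a product of at least $d$ such factors, then $F(x')\le\eta_0F(x'')$. If $k>k_1$, then $\lambda_kN_k=\lambda_{k_+}N_{k_+}F$ for such an $F$. The definition of $k_+$ gives $F(x_0+2d)\le1$, so $F\le\eta_0$ on $w$. If $k<k_0$, then $\lambda_{k_-}N_{k_-}=\lambda_kN_kF$ for such an $F$. Here $F(x_0-d)\ge1$, so $F\ge1/\eta_0$ on $w$. This proves \eqref{eq:small}.

By \eqref{eq:coef} and \eqref{eq:small}, an atom $f$ of index $k$ has $|f(x)|\le L\eta_0V_x$ on $J\cap w$. If $f$ vanishes on $I\cap w$, we approximate it by zero. Otherwise $I'=I\setminus\{\iota\}$ with $\iota\in w$. Put $k'=k(\iota)\in[k_-,k_+]$, and let $f'=\alpha'\omega_{I'}N_{k'}$ with $\alpha'$ chosen so that $f'(\iota)=f(\iota)$. Applying \eqref{eq:small} at $\iota$,
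\[
|\alpha'|=|\alpha|\frac{N_k(\iota)}{N_{k'}(\iota)}\le L\eta_0\lambda_{k'}.
\]
Hence $|f'(x)|\le L\eta_0V_x$ on $J$, while $f'=f$ on $I$. For large $L$, the function $f'$ is thus an atom with index in $[k_0,k_1]$, and $|f(x)-f'(x)|\le2L\eta_0V_x$ on $w$. The previous case applies to $f'$. This completes the proof of Theorem~\ref{thm:structure}.\qed

\section{The Decoding Algorithm}\label{sec:algorithm}
Let $K=100/\epsilon+8$, and take $\delta,\gamma,L_0$ and $\eta=2^{-\lfloor\gamma L\rfloor}$ from Theorem~\ref{thm:structure}. For positive integers $g$ and $L$, put $\kappa=2g\binom{L+2g}{2g}^2$. If $1\le g\le\beta L$ with $\beta$ small, then $\log(L\kappa^2)=O(\beta\log(1/\beta))L$. So we can fix a rational constant $\beta>0$ such that
\begin{equation}\label{eq:beta}
1/\beta\ge\max(L_0,2/\delta),\qquad16\beta/\delta<\epsilon,\qquad8L\kappa^2\eta\le1/50\ \text{ whenever }1\le g\le\beta L.
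\end{equation}

\subsection{Estimating One Error by Linear Programming}\label{sec:one}

\head{Input} We are given weights $V$ on $\cC_L$ satisfying the hypotheses of Theorem~\ref{thm:structure}, a rational vector $y$, and a set $X$ of erased coordinates. Each side is partitioned into intervals, called \emph{cells}, of length at most an integer $g\le\max(1,\beta L)$. We are also given two \emph{budgets} $t_1$ and $t_2$. They assign integers $t_i(B)\in[0,|B|]$ to the cells, with
\begin{equation}\label{eq:budget}
\sum_B\big(t_1(B)+t_2(B)\big)+|X|\le(1-25\epsilon)L.
\end{equation}
Say that $t_i$ \emph{explains} a vector $e$ if $e$ has at most $t_i(B)$ nonzero unerased entries in each cell $B$, and $y=u+e+\xi$ for some $u\in\cB$ and some $\xi$ with $\|\xi\|_\infty\le2^{-30L}$.

\head{Output} Either one of the budgets is rejected, in which case it explains no vector. Or we return a coordinate $p$ with $V_p\ge2^{-23L}$ and a rational $\hat e$, such that $|\hat e-e_p|\le V_p/50$ for every $e$ explained by either budget.

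\head{Algorithm} If $L<1/\beta$, all cells are singletons. By Theorem~\ref{thm:structure}(i) and \eqref{eq:budget}, some heavy coordinate $p$ is unerased and has both budgets equal to zero. Return $p$ and $\hat e=0$, which meets the specification.

Otherwise compute the windows of Theorem~\ref{thm:structure}(ii). Let $\tau_i(w)$ be the sum of $t_i(B)$ over the cells that meet $w$. A window meets at most two cells that it does not contain. There are at most $2L/d\le4/\delta$ windows, so
\[
\sum_w\big(\tau_1(w)+\tau_2(w)+|X\cap w|\big)\le(1-25\epsilon)L+16g/\delta<\sum_wr_w.
\]
Fix a window $w$ with $\tau_1+\tau_2+|X\cap w|<r_w$, where $\tau_i=\tau_i(w)$. For $x\in w':=w\setminus X$, define
\[
v_x=\frac1{\omega_{Q_w}(x)\,\omega_{w'\setminus\{x\}}(x)},\qquad\eta_x=\eta V_x+2^{-30L},\qquad\Omega_i(x)=\prod_{B\cap w\ne\emptyset}\big(|x-\min B|+g\big)^{t_i(B)}.
\]
Let $p\in w'$ maximize $\eta_x|v_x|\Omega_1(x)\Omega_2(x)$. For $i=1,2$, consider the following linear program $\mathrm{LP}_i$. Its unknowns are a polynomial $\Lambda_i$ of degree at most $\tau_i$, numbers $\zeta_i(x)$ for $x\in w'$, and a number $\hat e_i$. Its constraints are
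\begin{gather}
\Lambda_i(p)=1,\qquad|\Lambda_i(x)|\le\kappa\frac{\Omega_i(x)}{\Omega_i(p)},\qquad|\zeta_i(x)|\le\kappa\eta_x\frac{\Omega_i(x)}{\Omega_i(p)}\qquad(x\in w'),\label{eq:lp1}\\
\sum_{x\in w'}v_xq(x)\big(\Lambda_i(x)y_x-\zeta_i(x)\big)=v_pq(p)\hat e_i\qquad\text{for all polynomials $q$ with }\deg q\le\tau_{3-i}.\label{eq:lp2}
\end{gather}
It suffices to impose \eqref{eq:lp2} for monomials $q$. If some $\mathrm{LP}_i$ is infeasible, reject $t_i$. Otherwise solve both programs, and return $p$ and $\hat e=\hat e_1$.

\subsection{Correctness of the Estimate}

\head{The weight of $p$} By \eqref{eq:product}, $|v_x|$ varies over $w'$ by a factor of at most $2^{3L}$. Let $F$ be any set with exactly $t_i(B)$ points in each cell $B$ that meets $w$. Then
\[
(2L)^{\tau_i}\ge\Omega_i(x)\ge\prod_{j\in F}(|x-j|+1)\ge\tau_i!/2^{\tau_i}.
\]
So $\Omega_i$ varies by a factor of at most $(4L)^{\tau_i}/\tau_i!\le2^{6L}$. Since $|X\cap w|<r_w$, there is a heavy $x\in w'$, and it has $\eta_x\ge2^{-7L}$. The choice of $p$ now gives $\eta_p\ge2^{-22L}$. Consequently $\eta_p\le2\eta V_p$ and $V_p\ge2^{-23L}$.

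\head{A budget that explains a vector is not rejected} Suppose $t_i$ explains $e$. By Theorem~\ref{thm:structure},
\[
y_x=\omega_{Q_w}(x)P(x)+e_x+\xi'_x\quad(x\in w'),\qquad\deg P<d-r_w,\qquad|\xi'_x|\le\eta_x.
\]
Choose the set $F$ above so that it contains every $x\in w'$ with $e_x\ne0$. We claim that
\[
\Lambda_i(x)=\prod_{j\in F\setminus\{p\}}\frac{x-j}{p-j},\qquad\zeta_i(x)=\Lambda_i(x)\xi'_x,\qquad\hat e_i=e_p
\]
is a solution of $\mathrm{LP}_i$. The numerator of $\Lambda_i(x)$ is at most $\Omega_i(x)$ in absolute value. For $j\in B$ we have $|p-\min B|+g\le|p-j|+2g$, and each distance $|p-j|$ occurs at most twice. Hence
\[
\frac{\Omega_i(p)}{\prod_{j\in F\setminus\{p\}}|p-j|}\le2g\prod_{l=1}^L\Big(1+\frac{2g}l\Big)^2=\kappa,
\]
which proves \eqref{eq:lp1}. The left side of \eqref{eq:lp2} equals
\[
\sum_{x\in w'}\frac{q(x)\Lambda_i(x)P(x)}{\omega_{w'\setminus\{x\}}(x)}+v_pq(p)e_p .
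\]
The numerator here has degree at most $\tau_1+\tau_2+d-r_w-1\le|w'|-2$. So the sum vanishes, by Lagrange interpolation, and \eqref{eq:lp2} holds.

\head{The two programs agree} Take any solution of $\mathrm{LP}_1$ and any solution of $\mathrm{LP}_2$. Use $q=\Lambda_2$ in the first and $q=\Lambda_1$ in the second, and subtract. The terms involving $y$ cancel, leaving
\[
v_p(\hat e_1-\hat e_2)=\sum_{x\in w'}v_x\big(\Lambda_1(x)\zeta_2(x)-\Lambda_2(x)\zeta_1(x)\big).
\]
By \eqref{eq:lp1} and the choice of $p$, we get $|\hat e_1-\hat e_2|\le2L\kappa^2\eta_p$.

Now suppose either budget explains $e$. Then its program has a solution with value $e_p$. Applying the last inequality at most twice, and then \eqref{eq:beta},
\[
|\hat e-e_p|\le4L\kappa^2\eta_p\le8L\kappa^2\eta V_p\le V_p/50.
\]
We have proved the following.

\begin{lemma}\label{lem:one}
The algorithm of \S\ref{sec:one} runs in polynomial time and meets its output specification.
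\end{lemma}

\subsection{Successive Approximation}\label{sec:run}
We turn to Theorem~\ref{thm:integer}. We may assume $s=0$. Indeed, $b_0,\dots,b_{s-1}$ are known, so we can subtract the codeword with Newton side $(b_0,\dots,b_{s-1},0,\dots,0)$, shift, and multiply by $n!$ to clear denominators. This preserves the error positions and increases $\log Z$ by $O(n\log n)$.

Let $c\in\cC_n$ be the transmitted codeword, $X$ the set of erased coordinates, and $E$ the set of other coordinates received wrongly. Since $\epsilon$ can be taken arbitrarily small, it suffices to find $z_0$ when
\begin{equation}\label{eq:promise}
2|E|+|X|\le(1-32\epsilon)n.
\end{equation}

\head{Views} Let $N$ be the least power of two with $N\ge n$. A \emph{dyadic cell} is an interval $[j2^k,(j+1)2^k)\subseteq[0,N)$ on one side. A set $E'$ of coordinates gives each dyadic cell $B$ a \emph{label}, namely $|E'\cap B|$ rounded up to a multiple of $\max(1,\epsilon|B|)$. Each cell has at most $1+1/\epsilon$ possible labels. A cell $B$ is \emph{visible} from $m\in[0,N]$ if its distance from $m$ is at most $2|B|/\beta$. A \emph{view} at $m$ assigns a possible label to each cell visible from $m$. Only $O(\beta^{-1}\log 2N)$ cells are visible, so there are $n^{O_\epsilon(1)}$ views. The view given by $E$ is the \emph{true} view.

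For $1\le L\le m\le n$, a view at $m$ defines a budget on the times $[m-L,m)$ as follows. Let $g$ be the largest power of two not exceeding $\max(1,\beta L)$. Since $L<2g/\beta$, all dyadic cells of length $g$ that meet $[m-L,m)$ are visible. Intersect each of them with $[m-L,m)$. The budget of the intersection is the smaller of its size and the label of the cell.

Suppose the view comes from a set $E'$. Then the budget of each cell is at least the number of points of $E'$ in it. Moreover,
\begin{equation}\label{eq:rounding}
\text{the total budget exceeds the number of points of $E'$ at times $[m-L,m)$ by at most }3\epsilon L.
\end{equation}
Indeed, rounding adds at most $2\epsilon L$. At most four cells are truncated, and none if $g=1$, so these add at most $4\beta L\le\epsilon L$.

Call a pair of views at $m\in[1,n]$ \emph{admissible} if, for every $L\in[1,m]$, their budgets and the erasures at times $[m-L,m)$ satisfy \eqref{eq:budget}.

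\begin{lemma}\label{lem:run}
There is a polynomial time algorithm that takes the received word and an admissible pair of views at $m$, and either rejects one of the views or returns an integer. It never rejects the true view. If one of the views is true and an integer is returned, then that integer is $z_0$.
\end{lemma}
\begin{proof}
We describe and analyze the algorithm assuming that one of the views is true. If a step cannot be carried out, or the time bound is exceeded, then neither view is true, and we reject the first.

Discard all times from $m$ on. The \emph{age} of a coordinate at time $i$ is $m-1-i$. Throughout this proof, entries of age $k$ are multiplied by $\binom{m-1}k$. The codeword $c$ stays integral, and $z_0$ is unchanged. Since $\binom{m-1}i\binom ij=\binom{m-1}j\binom{m-1-j}{m-1-i}$, the entries of a codeword, indexed by age, now satisfy
\begin{equation}\label{eq:age}
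z_{(k)}=\sum_{l\ge k}(-1)^{m-1-l}\binom lkb_{(l)}.
\end{equation}

We maintain a vector $y$ and bounds $W_p$, which are powers of two. The invariant is that $e=y-c$ is supported on $E\cup X$ and that $|e_p|\le W_p$ for all $p$. Initially $y$ is the received word, with zeros at the erasures, and every $W_p$ is the least power of two above $2^{2n+1}Z$. Put $R=2^{100/\epsilon}$. As long as $\max_pW_pR^{\age(p)}\ge1/2$, we carry out the following round.

\medskip\noindent\textit{Step 1: Choose a scale.} Let $p^*$ attain the maximum. Write $k^*$ for its age and $W^*$ for its bound, and set
\[
L=\min\big(m,\lfloor(1+\epsilon)k^*\rfloor+1\big),\qquad\nu=2^{-40L}W^*.
\]
By linear programming, find a codeword $c'$ with $|y_p-c'_p|\le W_p$ for all $p$. One exists, namely $c$. Then $y-c'=u+e$, where the codeword $u=c-c'$ satisfies $|u_p|\le2W_p$.

Let $\xi$ be the codeword whose Newton side agrees with $u$ at ages at least $L$ and vanishes at smaller ages. Then $u-\xi$ vanishes on both sides at ages at least $L$. If $L=m$, then $\xi=0$. Otherwise $L-k^*\ge\epsilon L/2$. By \eqref{eq:age} and the choice of $p^*$, every entry of $\xi$ of age less than $L$ then has absolute value at most
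\[
\sum_{l\ge L}2^l\cdot2W^*R^{k^*-l}\le2^{L+2}R^{k^*-L}W^*\le\nu.
\]

\noindent\textit{Step 2: Estimate an error.} Keep only the ages $k<L$. Multiply the entries of age $k$ by
\[
\sigma_k=\frac{2^{L+5}}{W^*\binom{L-1}k},\qquad\text{so that}\qquad32\le\sigma_kW^*\le2^{6L},
\]
and multiply the Newton side by $(-1)^{m-L}$. At time $i=m-1-k$, the ratio $\binom{m-1}k/\binom{L-1}k$ equals $\binom{m-1}{m-L}/\binom i{m-L}$. So by the shifting property, $u-\xi$ becomes a codeword of $\cC_L$. It lies in the set $\cB$ defined by the weights
\[
V_p=\sigma_{\age(p)}(2W_p+\nu)\le2^{6L}\cdot3R^L\le2^{KL}.
\]
The entries of $\xi$ become at most $\sigma_k\nu\le2^{-34L}$ in absolute value. The coordinate $p^*$ now has time $L-1-k^*\le\epsilon L$.

Test by linear programming whether some element of $\cB$ is at least $1$ at $p^*$. If not, then in the units of Step 1 we have $|u_{p^*}|\le W^*/32+\nu\le W^*/16$. In that case take $p=p^*$ and $\hat e=(y-c')_{p^*}$.

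Otherwise the hypotheses of Theorem~\ref{thm:structure} hold. Apply Lemma~\ref{lem:one} to the rescaled $y-c'$ and the budgets of the two views. The budget of the true view explains the rescaled $e$. If a budget is rejected, reject its view and stop. If not, we obtain an estimate at a coordinate $p$ with $V_p\ge2^{-23L}\ge3\sigma_{\age(p)}\nu$. Thus $W_p\ge\nu$ and $V_p\le3\sigma_{\age(p)}W_p$. Undoing the rescaling gives an estimate $\hat e$ of $e_p$ with error at most $3W_p/50$.

In both cases we now have
\[
W_p\ge\nu,\qquad|\hat e-e_p|\le W_p/16.
\]

\noindent\textit{Step 3: Update.} Round $\hat e$ to the nearest multiple of $W_p/8$, so that $|\hat e-e_p|\le W_p/8$. If $|\hat e|>W_p/8$, then $e_p\ne0$, so $p\in E\cup X$, and we subtract $\hat e$ from $y_p$. Otherwise $|e_p|\le W_p/4$, and we leave $y_p$ unchanged. In either case, halve $W_p$. The invariant is preserved.

\medskip
In every round $W^*\ge R^{-m}/2$, so the bound being halved is at least $2^{-40m-1}R^{-m}$. There are therefore $O(n(n/\epsilon+\log Z))$ rounds, and all $y_p$ and $W_p$ are dyadic rationals of polynomial length. At the end every $W_p$ is below $1/2$, and rounding the evaluation entry of $y$ at time $0$ gives $z_0$.
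\end{proof}

\subsection{From Views to Error Correction}\label{sec:select}

\begin{lemma}\label{lem:endpoint}
Let $E_1$ and $E_2$ be sets of coordinates, each satisfying \eqref{eq:promise} in place of $E$. Then their views at some $m\in[1,n]$ form an admissible pair.
\end{lemma}
\begin{proof}
Write $F^{<m}$ for the part of a set $F$ before time $m$, and let
\[
\Phi(m)=(1-31\epsilon)m-|E_1^{<m}|-|E_2^{<m}|-|X^{<m}|.
\]
Then $\Phi(n)>0=\Phi(0)$, so the maximum of $\Phi$ on $[0,n]$ is attained at some $m\ge1$. For $L\le m$, the inequality $\Phi(m)\ge\Phi(m-L)$ says that the sizes of the three sets at times $[m-L,m)$ sum to at most $(1-31\epsilon)L$. Together with \eqref{eq:rounding}, this gives \eqref{eq:budget}.
\end{proof}

\head{Algorithm} Run the algorithm of Lemma~\ref{lem:run} on every admissible pair of views, at every $m\in[1,n]$. Call the integers returned \emph{candidates}. A view \emph{excludes} a candidate $\theta$ if some run involving that view rejects it or returns an integer other than $\theta$. A \emph{witness} for $\theta$ is a set $E'$ of coordinates with $2|E'|+|X|\le(1-32\epsilon)n$, none of whose views excludes $\theta$. Output a candidate that has a witness.

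\head{Correctness} Lemma~\ref{lem:endpoint} with $E_1=E_2=E$ shows that some run has two true views. That run returns $z_0$, so $z_0$ is a candidate. By Lemma~\ref{lem:run}, the set $E$ is a witness for it.

Conversely, let $E'$ be a witness for $\theta$. By Lemma~\ref{lem:endpoint}, some run uses the views of $E$ and $E'$. It does not reject the first, which is true. It does not reject the second, because $E'$ is a witness. So it returns an integer. This integer equals $z_0$ by Lemma~\ref{lem:run}, and it equals $\theta$ by the definition of a witness.

\head{Finding a witness} It remains to decide in polynomial time whether a candidate $\theta$ has a witness. For a dyadic interval $T=[i,i')\subseteq[0,N)$, a \emph{partial witness} consists of a set $E'$ of coordinates with times in $T\cap[0,n)$, and a label for every dyadic cell that is visible from some $m\in[i,i']$. We impose two conditions:
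\begin{itemize}
\item the cells whose times lie within $T$ carry the labels given by $E'$;
\item for no $m\in[i,i']\cap[1,n]$ does the resulting view at $m$ exclude $\theta$.
\end{itemize}
The \emph{signature} of a partial witness consists of its views at $i$ and $i'$, and the number of points of $E'$ on each side. There are $n^{O_\epsilon(1)}$ possible signatures. We compute which ones occur, for intervals of increasing length. When $|T|=1$, the signature determines the partial witness, and we enumerate.

Let $|T|>1$. The set of $m$ from which a given cell is visible is an interval. So any cell labelled in partial witnesses for both halves of $T$ is visible from the midpoint. The two cells with time interval $T$ are also visible from the midpoint. Hence partial witnesses for the two halves combine into one for $T$ exactly when their views at the midpoint agree, and the labels of those two cells match the summed counts. Every partial witness for $T$ arises in this way. Both the test and the resulting signature depend only on the two given signatures, so each step takes time $n^{O_\epsilon(1)}$.

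For $T=[0,N)$, all labels are those given by $E'$. So $\theta$ has a witness if and only if some signature for $[0,N)$ has total count $|E'|$ with $2|E'|+|X|\le(1-32\epsilon)n$.

There are $n^{O_\epsilon(1)}$ runs and candidates, and each run takes time polynomial in $n$ and $\log Z$. This proves Theorem~\ref{thm:integer}, and with it Theorem~\ref{thm:binary}.\qed

\end{document}
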